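\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Spherical floating bodies]{Non-spherical convex bodies with a spherical floating body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Must a convex body be a Euclidean ball if one of its floating bodies is? This variant of Ulam's floating body problem was recorded as open by Huang, Slomka and Werner. We show that the answer is negative in every dimension $n\ge3$, for a dense set of densities. The examples are smooth origin-symmetric bodies of revolution that bifurcate from balls in the presence of small divisors. We also show that, for almost every density, the ball is an isolated solution.
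\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K\subset\R^n$ be a convex body and let $0<\delta<1/2$. Remove from $K$ every open half-space that cuts off the volume $\delta\vol(K)$. What remains is the \emph{floating body} $K_\delta$ of B\'ar\'any--Larman \cite{BaL} and Sch\"utt--Werner \cite{SW}, the modern form of a construction of Dupin. Ulam asked whether a solid that floats in equilibrium in every position must be a ball, and Ryabogin \cite{Rya} found counterexamples of density $1/2$. Huang, Slomka and Werner \cite{HSW} expressed Ulam's condition by saying that the centroids of the removed caps form a sphere. They pointed out that the corresponding question for the floating body itself was open.

\begin{question}
Suppose that $K_\delta$ is a Euclidean ball of positive radius for some $\delta$. Must $K$ be a Euclidean ball?
\end{question}

The hypothesis says that all hyperplanes tangent to some sphere cut off the same volume from $K$. This is also the first case of a problem of Nagy, Sch\"utt and Werner \cite{NSW}, who ask which bodies are characterized by any one of their floating bodies.

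In the plane the answer is yes, by a classical argument. Each cutting chord is bisected by its point of tangency, so consecutive tangent chords subtend equal angles at the center. That angle is determined by the rotation number of the chord map, so it does not depend on the starting point. In higher dimensions, Kurusa and \'Odor \cite{KO1,KO2} obtained affirmative answers under further hypotheses. For instance, $K$ is a ball if both its caps and its tangent sections have the same volumes as those of a ball.

The closest earlier work concerns the problem of Barker and Larman \cite{BL}, in which caps are replaced by sections. For bodies of revolution in $\R^4$, Haddad and Ryabogin \cite{HR} related that problem to circle dynamics, and Haddad \cite{Had} constructed approximate counterexamples. Two recent preprints give exact counterexamples in $\R^4$, one by a computer-assisted KAM scheme \cite{P1} and one at rational angles \cite{P2}. Formal expansions for Ulam's problem in $\R^3$ go back to Wegner \cite{Weg}.

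We answer the Question in all remaining dimensions. Let $B$ denote the unit ball.

\begin{main}\label{thmA}
Let $n\ge3$. For every $\delta_0$ in a dense subset of $(0,1/2)$ there are numbers $\delta_j\to\delta_0$ and convex bodies $K^j\subset\R^n$, none of them an ellipsoid, such that
\[
(K^j)_{\delta_j}=B .
\]
The $K^j$ are origin-symmetric bodies of revolution with smooth, positively curved boundary, and they converge smoothly to a ball. In particular, the Question has a negative answer for a dense set of densities.
\end{main}

The linearized problem at a ball is the spherical cap transform. Its multipliers are values of Gegenbauer polynomials. It has a kernel for a dense set of radii \cite{Ung}, and small divisors at the other radii \cite{Rub}. We first construct approximate solutions issuing from the kernel. We then make the chord map of the meridian conjugate to a carefully chosen rotation, which allows us to invert the linearized operator and run a Newton scheme. No numerical computation is used.

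The next result complements Theorem~\ref{thmA}.

\begin{main}\label{thmB}
Let $n\ge3$. For almost every $\delta\in(0,1/2)$, the ball whose $\delta$-floating body is $B$ is isolated, in the smooth topology, among the convex bodies with $K_\delta=B$.
\end{main}

Its proof uses the interpolation argument of Kiyohara \cite{Kiy} together with a Borel--Cantelli bound for Gegenbauer multipliers. This combination is due to Junior and Miranda \cite{JM}, in the setting of families of constant mean curvature spheres.

\subsection*{Organization of the Paper}
Section~\ref{sec2} sets up the cap volume functional and a parametrization of bodies of revolution. In Section~\ref{sec31} we state three propositions and deduce the theorems. The propositions are proved in Sections~\ref{sec32} and~\ref{sec33}. Appendix~\ref{appA} contains the Newton scheme, and Appendix~\ref{appB} the choice of the rotation.

\section{Radial perturbations}\label{sec2}

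\subsection{Notation}
Fix $n\ge3$ and put $\Sp=\Sp^{n-1}$ and $\lambda=(n-2)/2$. Points of $\Sp$ are written $x=(x',\cos\theta)$ and $y=(y',\cos\phi)$. Let $C^\nu_k$ be the Gegenbauer polynomials, and let $Y_k$ be the $L^2(\Sp)$-normalized multiple of $C_k^\lambda(\cos\theta)$.

Let $\mathcal E$ and $\mathcal O$ be the spaces of smooth $\pi$-periodic functions of $\theta$ that are even and odd, respectively. We identify $\mathcal E$ with the even zonal functions on $\Sp$, whose expansions involve the $Y_k$ with $k$ even. We write $\overline g$ for the mean of $g$ with respect to $d\theta$, and $\|\cdot\|_m$ for the $C^m$ norm in $\theta$. For $g\in\mathcal E$ we also use
\[
|g|_m^2=\sum_k(1+k)^{2m}\langle g,Y_k\rangle^2 .
\]
Sobolev's inequality gives $\|g\|_m\le C_m|g|_{m+n}$. Conversely $|g|_m\le C_m\|g\|_{m+2}$, because $\cos l\theta$ is a polynomial of degree $l$ on $\Sp$ bounded by $1$.

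The letter $d$ denotes a loss of derivatives. It is an integer, independent of $m$ and of the small parameter $\eps$, which we increase finitely many times.

\subsection{The cap volume functional}
For a smooth $h:\Sp\to(0,1)$, let $K(h)$ be the body with radial function $1/h$. It is convex and positively curved if $h$ is $C^2$-close to a constant. The volume of $\{z\in K(h):\langle z,x\rangle\ge1\}$ is
\[
\V(h)(x)=\frac1n\int_{\langle x,y\rangle>h(y)}\bigl(h(y)^{-n}-\langle x,y\rangle^{-n}\bigr)\,dy .
\]
When $K(h)$ is convex,
\begin{equation}\label{eq:float}
K(h)_\delta=B\quad\Longleftrightarrow\quad \V(h)\equiv\delta\vol K(h).
\end{equation}
Indeed, $K(h)_\delta=\bigcap_x\{\langle\cdot,x\rangle\le t(x)\}$, where the cutting height $t$ is continuous. If this set is $B$, then $t\ge1$, and $t(x_0)>1$ would make $x_0$ an interior point. So $t\equiv1$. The converse is clear.

The density $\delta(r)$ corresponding to $h\equiv\cos r$ defines a diffeomorphism $(0,\pi/2)\to(0,1/2)$.

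For $h$ near a constant, the domain of integration is a radial graph about $x$, given by the implicit function theorem. Hence $\V$ is, near each constant, a $C^l$ map from $C^{m+l+1}(\Sp)$ to $C^m(\Sp)$, for all $l$ and $m$. Since the integrand vanishes on the boundary,
\begin{equation}\label{eq:DV}
D\V(h)g\,(x)=-\int_{\langle x,y\rangle>h(y)}h(y)^{-n-1}g(y)\,dy .
\end{equation}
For a function $e$ on $\Sp\times\Sp$, define
\begin{align*}
R_r[e]g(x)&=\int_{\langle x,y\rangle>\cos r}e(x,y)g(y)\,dy,\\
\widetilde R_r[e]g(x)&=\int_\Sp(\langle x,y\rangle-\cos r)_+\,e(x,y)g(y)\,dy ,
\end{align*}
and put $R_r=R_r[1]$ and $\widetilde R_r=\widetilde R_r[1]$. By the Funk--Hecke formula, these last two operators act on spherical harmonics of degree $k$ as scalars $\mu_k(r)$ and $\widetilde\mu_k(r)$. With $P_k^\nu=C_k^\nu/C_k^\nu(1)$, Rodrigues' formula gives
\begin{equation}\label{eq:mu}
\begin{aligned}
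\mu_k'(r)&=|\Sp^{n-2}|\,\sin^{n-2}r\;P_k^\lambda(\cos r),\\
\mu_k(r)&=\tfrac{|\Sp^{n-2}|}{n-1}\sin^{n-1}r\;P_{k-1}^{\lambda+1}(\cos r)&&(k\ge1),\\
\widetilde\mu_k(r)&=\tfrac{|\Sp^{n-2}|}{n^2-1}\sin^{n+1}r\;P_{k-2}^{\lambda+2}(\cos r)&&(k\ge2).
\end{aligned}
\end{equation}
Darboux's formula \cite[Section 8.21]{Sze} states that, locally uniformly in $r\in(0,\pi)$,
\begin{equation}\label{eq:darboux}
P_l^\nu(\cos r)=\frac{c_\nu}{(l\sin r)^\nu}\Bigl(\cos\bigl((l+\nu)r-\tfrac{\nu\pi}2\bigr)+O(1/l)\Bigr),\qquad c_\nu>0 .
\end{equation}
In particular $\widetilde\mu_k(r)=O(k^{-\lambda-2})$.

Pairing \eqref{eq:DV} with $Y_k$ and integrating first in $x$, we obtain
\begin{equation}\label{eq:coef}
\langle D\V(h)g,Y_k\rangle=-\int_\Sp h^{-n-1}\mu_k(\arccos h)\,g\,Y_k .
\end{equation}

A \emph{weight} is a smooth function $e(\theta,\phi,u)$ on $(\R/2\pi\mathbb Z)^2\times[-2,2]$ that is even in $\theta$, even in $\phi$, and invariant under $(\theta,\phi)\mapsto(\theta+\pi,\phi+\pi)$. Its $C^m$ norm is denoted $\|e\|_m$. Setting $u=\langle x',y'\rangle$ turns it into a function on $\Sp\times\Sp$. The operators $R_r[e]$ and $\widetilde R_r[e]$ preserve even zonal functions.

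\begin{lem}\label{lem:matrix}
Let $\Lambda Y_k=(1+k)^{\lambda+2}Y_k$, let $e$ be a weight, and let $E$ be either $R_r[e]$ or $\Lambda\widetilde R_r[e]$. Locally uniformly in $r$, and for $g\in\mathcal E$,
\[
|Eg|_0\le C\|e\|_d|g|_0,\qquad |Eg|_m\le C\|e\|_d\,|g|_m+C_m\|e\|_{m+d}\,|g|_0 ,
\]
where $C$ does not depend on $m$.
\end{lem}

\begin{proof}
Expanding in $\cos l\theta\cos l'\phi$ and using Bernstein's inequality, we see that $\|e\|_{C^m(\Sp\times\Sp)}\le C_m\|e\|_{m+d}$. We can therefore write $e=\sum_i\psi_i(x)\chi_i(y)$, where $\psi_i$ and $\chi_i$ are spherical harmonics whose degrees add up to $l_i$, and
\[
\sum_i(1+l_i)^m\|\psi_i\|_\infty\|\chi_i\|_\infty\le C_m\|e\|_{m+d}.
\]
The number $\langle\widetilde R_r(\chi_iY_{k'}),\psi_iY_k\rangle$ vanishes unless $|k-k'|\le l_i$. Since $\psi_iY_k$ involves only degrees at least $k-l_i$, its modulus is at most
\[
C(1+l_i)^{\lambda+2}(1+k)^{-\lambda-2}\|\psi_i\|_\infty\|\chi_i\|_\infty .
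\]
The same argument applies to $R_r$, whose multipliers are bounded. In both cases
\[
|\langle EY_{k'},Y_k\rangle|\le C_m\|e\|_{m+d}(1+|k-k'|)^{-m}.
\]
Now use $(1+k)^m\le2(1+k')^m+C_m|k-k'|^m$ and Young's inequality.
\end{proof}

\subsection{Representation of bodies of revolution}
Let $\alpha$ range over a compact subinterval of $(0,\pi/2)$, and write $f_\pm(\phi)=f(\phi\pm\alpha)$. For small $w\in\mathcal O$, set
\[
\Theta=\mathrm{id}+w,\qquad \Phi=\tfrac12(\Theta_++\Theta_-),\qquad\varrho=\tfrac12(\Theta_+-\Theta_-),
\]
and define $h_{\alpha,w}\in\mathcal E$ by $h_{\alpha,w}\circ\Phi=\cos\varrho$. The meridian of $K(h_{\alpha,w})$ is traced by the intersection of the tangents to the unit circle at the angles $\Theta_\pm(\phi)$. Its chord map is thus conjugate to the rotation by $2\alpha$; compare \cite{Had,P1}. The equation to be solved is $\G_\alpha(z)=0$, where
\[
\G_\alpha(z)=\V(h_{\alpha,w})\circ\Theta-v,\qquad z=(w,v)\in\mathcal O\times\R .
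\]
We put $\|z\|_m=\|w\|_m+|v|$.

We shall use the functions $U=\cos\alpha-\cos\theta\cos\phi$ and
\[
\Delta=\sin^2\theta\sin^2\phi-U^2=(\cos(\theta-\phi)-\cos\alpha)(\cos\alpha-\cos(\theta+\phi)).
\]
Note that $\langle x,y\rangle-\cos\alpha=u-U$. Each factor of $\Delta$ vanishes simply. Hence a smooth function of $(\theta,\phi)$ that vanishes on the four circles $\phi=\pm\theta\pm\alpha$ can be divided by $\Delta$, with a loss of two derivatives.

For fixed $x$, the vector field $X=|y'|^2x'-\langle x',y'\rangle y'$ in the variable $y$ is tangent to $\Sp$ and annihilates functions of $\phi$. It satisfies
\begin{equation}\label{eq:X}
Xu=\sin^2\theta\sin^2\phi-u^2,\qquad\operatorname{div}X=-(n-2)u .
\end{equation}

\begin{lem}\label{lem:weights}
If $\|w\|_d$ is small, there is a weight $A$ such that
\begin{equation}\label{eq:A}
\begin{gathered}
(D\V(h_{\alpha,w})g)\circ\Theta=-R_\alpha[A](g\circ\Phi)\qquad(g\in\mathcal E),\\
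\|A-\cos^{-n-1}\alpha\|_m\le C_m\|w\|_{m+d}.
\end{gathered}
\end{equation}
Moreover, $\G=\G_\alpha$ satisfies
\begin{equation}\label{eq:tame}
\begin{gathered}
\|\G(z)\|_m\le C_m(1+\|z\|_{m+d}),\\
\|D\G(z)\xi\|_0\le C_0\|\xi\|_d,\qquad\|D^2\G(z)(\xi,\xi)\|_0\le C_0\|\xi\|_d^2 .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Put $p=\sin\Theta(\theta)/\sin\theta$ and $q=\sin\Phi(\phi)/\sin\phi$. In the integrals defining $\V$ and $D\V$, replace $x$ by $(px',\cos\Theta)$ and $y$ by $(qy',\cos\Phi)$. The Jacobian in $y$ is $q^{n-2}\Phi'$. The domain becomes $\{u>\widetilde U\}$, where
\[
\widetilde U=\frac{\cos\varrho(\phi)-\cos\Theta(\theta)\cos\Phi(\phi)}{pq}.
\]
If $\theta=\phi\pm\alpha$, then $\Theta(\theta)=\Phi(\phi)\pm\varrho(\phi)$, so $\widetilde U=\sin\theta\sin\phi=U$. By evenness, $\widetilde U=U$ on all four circles. Thus $\widetilde U=U+\Delta\eta$, with $\eta(\theta,\phi)$ smooth and small.

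Let $u_t(u)$ be the flow of $\dot u=\sin^2\theta\sin^2\phi-u^2$. Then $u_t(U)=U+\Delta s(t)$, where $s(0)=0$ and $\dot s=1-2Us-\Delta s^2$. Hence $u_\kappa(U)=\widetilde U$ for
\[
\kappa(\theta,\phi)=\int_0^\eta\frac{ds}{1-2Us-\Delta s^2}.
\]
By \eqref{eq:X}, the time-one map of $\kappa X$ preserves $\phi$ and sends $\{u>U\}$ onto $\{u>\widetilde U\}$. After this second change of variables, the total Jacobian is
\[
\mathcal J=q^{n-2}\Phi'\exp\Bigl(-(n-2)\int_0^\kappa u_t(u)\,dt\Bigr).
\]
This gives the identity in \eqref{eq:A}, with $A=\mathcal J\cos^{-n-1}\varrho$. It also gives $\V(h_{\alpha,w})\circ\Theta=R_\alpha[W]1$, with
\[
W=\tfrac1n\mathcal J\bigl(\cos^{-n}\varrho-\chi(pq\,u_\kappa(u)+\cos\Theta\cos\Phi)\bigr).
\]
Here $\chi\in C^\infty(\R)$ is a fixed function that equals $t^{-n}$ for $t\ge\frac12\cos\alpha$, for all $\alpha$ in our interval.

The weights $A$ and $W$ are obtained from $w$ by finitely many operations of two kinds. The first are linear maps losing a fixed number of derivatives: shifts, differentiation, and division by $\sin\theta$, $\sin\phi$ or $\Delta$. The second are substitutions into smooth functions. Also $A=\cos^{-n-1}\alpha$ when $w=0$. The estimates now follow from Moser's inequality
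\[
\|F(\cdot,f)-F(\cdot,0)\|_m\le C_m\|f\|_m\qquad\text{for bounded }\|f\|_0,
\]
the chain rule, and Lemma~\ref{lem:matrix}.
\end{proof}

\section{Bodies with a spherical floating body}

\subsection{Motivation and main arguments}\label{sec31}
By \eqref{eq:DV}, the derivative of $\V$ at $c_0=\cos r_0$ is $L=-c_0^{-n-1}R_{r_0}$. Its kernel in $\mathcal E$ is governed by the set
\[
\mathcal R=\{k\ge2\text{ even}:\mu_k(r_0)=0\}.
\]
We do not need $\mathcal R$ to be a singleton, or even finite. Call $r_0\in(0,\pi/2)$ \emph{admissible} if $r_0/\pi$ is irrational, $\mathcal R$ is nonempty, and any two distinct elements of $\mathcal R$ differ by more than $k_0=\min\mathcal R$.

\begin{prop}\label{prop:dense}
Admissible radii are dense in $(0,\pi/2)$.
\end{prop}

\begin{prop}\label{prop:formal}
Let $r_0$ be admissible. There are polynomials in $\eps$,
\[
h_\eps=c_0+\eps h_1+\cdots\in\mathcal E,\qquad\alpha_\eps=r_0+\eps\alpha_1+\cdots\in\R,
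\]
and $z_\eps=(w_\eps,v_\eps)\in\mathcal O\times\R$, with $w_0=0$, $h_1$ nonconstant and $\alpha_1\ne0$, such that in every $C^m$ norm
\[
\V(h_\eps)=v_\eps+O(\eps^{101}),\qquad h_{\alpha_\eps,w_\eps}=h_\eps+O(\eps^{101}).
\]
Moreover, there are numbers $\nu_k$ with $\inf_{k\in\mathcal R}\nu_k>0$ such that
\begin{equation}\label{eq:block}
\langle D^2\V(c_0)(h_1,Y_{k'}),Y_k\rangle=\frac{\mu_k'(r_0)\,\nu_k}{c_0^{n+1}\sin r_0}\,\delta_{kk'}\qquad(k,k'\in\mathcal R).
\end{equation}
\end{prop}

The condition $\alpha_1\neq0$ is what controls the small divisors. Near $h_\eps$ the linearized operator will reduce to $R_{\alpha_\eps}$ plus an error of size $\eps k^{-\lambda-2}$ in degree $k$. Because $\alpha_\eps$ moves with nonzero speed, we can choose $\eps$ so that, in all high degrees, $|\mu_k(\alpha_\eps)|$ exceeds any prescribed multiple of this error. The finitely many remaining resonant degrees are handled by \eqref{eq:block}. The result is an approximate inverse.

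\begin{prop}\label{prop:inverse}
Let $r_0$ be admissible. There are $d$, constants $C_m$, and arbitrarily small $\eps>0$ with the following property. Put $\G=\G_{\alpha_\eps}$ and $M=\eps^{-5}$. Whenever $\|z-z_\eps\|_d\le1/M$, there is $\xi\in\mathcal O\times\R$ such that
\begin{equation}\label{eq:inverse}
\begin{gathered}
\|\xi\|_0\le M\|\G(z)\|_d,\qquad\|\xi\|_m\le C_mM(1+\|z\|_{m+d}),\\
\|\G(z)+D\G(z)\xi\|_0\le M\|\G(z)\|_d^2 .
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $r_0$ be admissible and $\delta_0=\delta(r_0)$. These densities are dense by Proposition~\ref{prop:dense}. Take a small $\eps$ as in Proposition~\ref{prop:inverse}. By Proposition~\ref{prop:formal},
\[
\|\G(z_\eps)\|_0\le C\eps^{101}\le M^{-20}.
\]
In view of \eqref{eq:tame} and \eqref{eq:inverse}, Lemma~\ref{lem:newton} provides a smooth zero $z=(w,v)$ of $\G$ with $\|z-z_\eps\|_m\le C_m\eps^5$ for all $m$. The function $h=h_{\alpha_\eps,w}\in\mathcal E$ satisfies
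\[
\V(h)\equiv v,\qquad h=c_0+\eps h_1+O(\eps^2)\quad\text{in every }C^m .
\]
Thus $K(h)$ is a smooth, positively curved, origin-symmetric convex body of revolution, and it is not a ball. By \eqref{eq:float}, $K(h)_\delta=B$ for $\delta=v/\vol K(h)$, and $\delta\to\delta_0$ as $\eps\to0$. Finally, $K(h)$ is not an ellipsoid, since an ellipsoid is homothetic to its floating bodies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The function $\mu_k$ has at most $k$ zeros in $(0,\pi/2)$. By the Borel--Cantelli lemma, almost every $r$ is a zero of no $\mu_k$ and is at distance at least $k^{-3}$ from the zeros of $\mu_k$ for all large $k$. For such $r$, Lemma~\ref{lem:zeros}(b) gives $|\mu_k(r)|\ge ck^{-s}$ for all $k\ge1$, where $s=\lambda+3$.

Let $\mathcal F(h)=\V(h)/\vol K(h)$. On harmonics of degree $k\ge1$, $D\mathcal F(\cos r)$ acts as a fixed nonzero multiple of $\mu_k(r)$. It is nonzero on constants, because $\delta'(r)\ne0$. Suppose that $\mathcal F(\cos r+f)\equiv\delta(r)$ with $f$ small, and put $t=n+3$. Taylor's formula, Sobolev's inequality and interpolation on $\Sp$ give
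\[
\|f\|_{H^{-s}}\le C\|D\mathcal F(\cos r)f\|_{L^2}\le C\|f\|_{H^t}^2\le C\|f\|_{H^{-s}}\|f\|_{H^{2t+s}}.
\]
So $f=0$ once $\|f\|_{H^{2t+s}}$ is small. The theorem follows from \eqref{eq:float}.
\end{proof}

\subsection{Resonant radii and approximate solutions}\label{sec32}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Put $\nu=n/2$ and let $p_l$ be the monic multiple of $C_l^\nu$. By \eqref{eq:mu}, $\mu_k(r_0)=0$ means $p_{k-1}(c_0)=0$. With $p_{-1}=0$, we have $p_{l+1}=tp_l-b_lp_{l-1}$, where
\[
4b_l=1-\nu(\nu-1)\Bigl(\frac1{l+\nu-1}-\frac1{l+\nu}\Bigr).
\]
The $b_l$ are rational, and they increase strictly because $\nu>1$. If $l\ge-1$ and $p_l(c_0)=0$, then $p_{l+1}(c_0)\ne0$, and the recurrence gives
\begin{equation}\label{eq:assoc}
\begin{gathered}
p_{l+2s}(c_0)=c_0\,F_{l,s}(c_0^2)\,p_{l+1}(c_0),\\
F_{l,s}(T)=T^{s-1}-(b_{l+2}+\dots+b_{l+2s-1})T^{s-2}+\dots\in\mathbb Q[T].
\end{gathered}
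\end{equation}

Let $F=F_{-1,i+1}$, so that $p_{2i+1}(t)=tF(t^2)$. We show by Eisenstein's criterion, as is classical for Legendre polynomials, that $F$ is irreducible for infinitely many $i$. By the hypergeometric representation of $C_{2i+1}^\nu$ \cite[Section 4.7]{Sze}, $F(T)$ is proportional to each of
\begin{gather*}
\sum_{j=0}^i(-T)^j\binom ij\prod_{l=1}^j\frac{n+2i+2l}{2l+1},\\
\sum_{j=0}^i(T-1)^j\binom ij\prod_{l=1}^j\frac{n+2i+2l}{n-1+2l}.
\end{gather*}
If $n$ is odd, choose $i$ so that $p=n+2i+2$ is prime. In the first sum, the constant term is $1$ and every other coefficient has $p$-adic valuation $1$. If $n$ is even, choose $i$ so that $p=n-1+2i$ is prime. In the second sum, the numerators $n+2i+2l$ lie strictly between $p$ and $2p$. So the top coefficient has valuation $-1$ and the others have valuation $0$. In both cases $F$ is irreducible over $\mathbb Q$.

Take such an $i$ large, put $k_0=2i+2$, and let $r_0\in(0,\pi/2)$ be any zero of $\mu_{k_0}$. Then $F$ is the minimal polynomial of $c_0^2$. Hence $F_{l,s}(c_0^2)\ne0$ for $s\le i$. The same holds for $s=i+1$ and $l\ge0$, since monotonicity of the $b_l$ gives $F_{l,i+1}\ne F$. By \eqref{eq:assoc}, $k_0=\min\mathcal R$, and distinct elements of $\mathcal R$ differ by more than $k_0$.

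The trace of $4c_0^2=2+2\cos2r_0$ is
\[
4(b_1+\dots+b_{2i})=2i+1-\nu+\frac{\nu(\nu-1)}{2i+\nu},
\]
which is not an integer when $i$ is large. So $4c_0^2$ is not an algebraic integer, and $r_0/\pi$ is irrational. Thus $r_0$ is admissible. By \eqref{eq:darboux}, the zeros of $\mu_{k_0}$ become dense as $k_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:formal}]
Let $\mathcal P$ be the linear span of the $Y_k$ with $k$ even, and $\mathcal K$ that of the $Y_k$ with $k\in\mathcal R$. Differentiating \eqref{eq:coef} shows that $\langle D^l\V(c_0)(g_1,\dots,g_l),Y_k\rangle$ is a multiple of $\int g_1\cdots g_lY_k$. So every derivative of $\V$ at $c_0$ preserves $\mathcal P$. For $l=2$ we get
\begin{equation}\label{eq:quad}
\langle D^2\V(c_0)(g_1,g_2),Y_k\rangle=\frac{\mu_k'(r_0)}{c_0^{n+1}\sin r_0}\int_\Sp g_1g_2Y_k\qquad(k\in\mathcal R).
\end{equation}

\emph{The first-order term.} Put $\sigma_i=(\lambda)_i/i!$. Dougall's formula \cite[Section 6.8]{AAR} states that, if $a+b+c=2s$ and $a,b,c\le s$, then
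\[
\int_\Sp C_a^\lambda C_b^\lambda C_c^\lambda=c_n\frac{(2\lambda)_s}{(\lambda)_{s+1}}\,\sigma_{s-a}\sigma_{s-b}\sigma_{s-c}.
\]
The generating function shows that $C_{k_0}^\lambda(\cos\theta)$ has mean $\sigma_{k_0/2}^2$ in $\theta$. Let $H$ be the multiple of $Y_{k_0}$ with $\overline H=1$. For $k\ge k_0$ we obtain
\[
\gamma_k:=\int_\Sp HY_k^2=\prod_{l=1}^{k_0/2}\frac{(k+\lambda)^2-(\lambda+l-1)^2}{(k+\lambda)^2-l^2}.
\]
If $n\ge4$, then $\lambda\ge1$, and so $0<\gamma_{k_0}\le\gamma_k\le1$. If $n=3$, each factor is at least $1$, and replacing $\lambda+l-1$ by $l-1$ gives a telescoping upper bound. In that case $1\le\gamma_k\le4/3$.

Set $h_1=H-\gamma_{k_0}/2$ and $\nu_k=\gamma_k-\gamma_{k_0}/2$. In both cases
\[
\overline{h_1}\ge\tfrac13,\qquad\inf_{k\ge k_0}\nu_k>0 .
\]
For $k,k'\in\mathcal R$ we have
\[
\int h_1^2Y_k=0,\qquad\int h_1Y_kY_{k'}=\nu_k\delta_{kk'} .
\]
The first identity holds for $k=k_0$ by the choice of the constant in $h_1$, and for the other $k$ because $k>2k_0$. The second uses $|k-k'|>k_0$ for $k\ne k'$. Together with \eqref{eq:quad}, this proves \eqref{eq:block}.

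\emph{Higher-order terms.} We choose $h_i\in\mathcal P$ so that the coefficient of $\eps^i$ in $\V(c_0+\sum\eps^lh_l)$ is constant. For $i=1$ this coefficient is the constant $Lh_1$. For $i=2$ it is $Lh_2+\frac12D^2\V(c_0)(h_1,h_1)$. The last term is orthogonal to $\mathcal K$, so it can be cancelled by the choice of $h_2$. For $i\ge3$ the coefficient is
\[
Lh_i+D^2\V(c_0)(h_1,h_{i-1})+f_i,
\]
where $f_i\in\mathcal P$ depends only on $h_1,\dots,h_{i-2}$. Adding an element of $\mathcal K$ to $h_{i-1}$ leaves the earlier coefficients unchanged. By \eqref{eq:block}, we can use this to remove the $\mathcal K$-component, and then cancel the rest with $h_i$. Truncating at degree $100$ gives $h_\eps$ and $v_\eps$.

\emph{The conjugacy.} We solve $h_\eps\circ\Phi=\cos\varrho$ in powers of $\eps$. At order $i$, the coefficients $\alpha_i$ of $\alpha_\eps$ and $w^{(i)}$ of $w_\eps$ must satisfy
\[
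\sin r_0\Bigl(\alpha_i+\tfrac12\bigl(w^{(i)}(\phi+r_0)-w^{(i)}(\phi-r_0)\bigr)\Bigr)=g_i(\phi).
\]
Here $g_1=-h_1$, and each $g_i\in\mathcal E$ is a trigonometric polynomial determined by the earlier steps. Since $r_0/\pi$ is irrational, there is a solution in which $w^{(i)}\in\mathcal O$ is a trigonometric polynomial. In particular $\alpha_1=-\overline{h_1}/\sin r_0\ne0$. We again truncate at degree $100$.
\end{proof}

\subsection{The linear bound}\label{sec33}
We first reduce $R_\alpha[A]$ to $R_\alpha$, up to an operator that is smoother by one order. Reductions of this kind are familiar from water wave theory \cite{IPT}.

Suppose that
\begin{equation}\label{eq:dio}
|\sin k\alpha|\ge c\,k^{-\tau}\qquad(k\ge1).
\end{equation}
For $\pi$-periodic $f$ with $\overline f=0$, Fourier series then give a unique $\pi$-periodic solution of $\zeta_+-\zeta_-=f$ with mean zero. It satisfies $\|\zeta\|_m\le C_m\|f\|_{m+d}$. It is odd if $f$ is even, and even if $f$ is odd.

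\begin{lem}\label{lem:reduce}
Assume \eqref{eq:dio}, and let $\|w\|_d$ be small. There are positive $a_1,a_2\in\mathcal E$ and a weight $e$ such that, on $\mathcal E$,
\[
R_\alpha[A]=a_1\bigl(R_\alpha+\widetilde R_\alpha[e]\bigr)a_2 ,
\]
and $\|a_1-\cos^{-n-1}\alpha\|_m+\|a_2-1\|_m+\|e\|_m\le C_m\|w\|_{m+d}$.
\end{lem}

\begin{proof}
Put $A_0(\theta,\phi)=A(\theta,\phi,U)$ and $\ell(\theta)=\log A_0(\theta,\theta+\alpha)$. Let $\ell_2\in\mathcal E$ be the mean-zero solution of
\[
\ell_2(\theta+\alpha)-\ell_2(\theta-\alpha)=\ell(\theta)-\ell(-\theta).
\]
Then $\ell_1(\theta)=\ell(\theta)-\ell_2(\theta+\alpha)$ is also even. Set $a_i=\exp\ell_i$. The function $A_0/(a_1(\theta)a_2(\phi))-1$ vanishes on $\phi=\theta+\alpha$, and by evenness wherever $\Delta=0$. Therefore
\[
\frac A{a_1(\theta)a_2(\phi)}=1+(u-U)e_0+\Delta e_1
\]
for weights $e_0$ and $e_1$, where $e_1$ is independent of $u$.

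By \eqref{eq:X}, $\Delta=X(u-U)+(u-U)(u+U)$. For $g\in\mathcal E$, the field $X$ annihilates $e_1g$. Integration by parts gives
\[
\int_{u>U}X(u-U)\,e_1g\,dy=(n-2)\int_\Sp(u-U)_+\,u\,e_1g\,dy .
\]
So the identity holds with $e=e_0+(U+(n-1)u)e_1$. The estimates follow from \eqref{eq:A}, as in Lemma~\ref{lem:weights}.
\end{proof}

\begin{lem}\label{lem:invert}
Let $r_0$ be admissible. There are arbitrarily small $\eps>0$ such that, for $\alpha=\alpha_\eps$, condition \eqref{eq:dio} holds with constants independent of $\eps$, and the following is true. If $\|w-w_\eps\|_d\le\eps^5$, then $R_\alpha[A]$ is invertible on $\mathcal E$, and
\[
\|R_\alpha[A]^{-1}\psi\|_m\le C_m\eps^{-2}\bigl(\|\psi\|_{m+d}+\|w\|_{m+d}\|\psi\|_d\bigr).
\]
\end{lem}

\begin{proof}
\emph{Step 1: the choice of $\eps$.} Let $\Gamma\ge1$ be a constant to be fixed in Step 3. Since $\alpha_1\ne0$, the image of $[\eps_0/2,\eps_0]$ under $\eps\mapsto\alpha_\eps$ is an interval of length comparable to $\eps_0$. Apply Proposition~\ref{prop:avoid} to it, with $J$ a neighborhood of $r_0$. We obtain $N=N(\Gamma)$ and arbitrarily small $\eps$ such that
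\begin{equation}\label{eq:good}
\dist\bigl(\alpha,Z_k\cup\tfrac\pi k\mathbb Z\bigr)\ge\Gamma\eps/k^2\qquad(k>N),
\end{equation}
where $Z_k$ is the set of zeros of $\mu_k$ near $J$. From now on $\eps$ is small in terms of $\Gamma$ and $N$.

The number $e^{ir_0}$ is algebraic and is not a root of unity. Baker's theorem on linear forms in logarithms \cite[Theorem 3.1]{Bak} therefore gives $|\sin kr_0|\ge ck^{-\tau_0}$ for some $c,\tau_0>0$ and all $k\geq1$. If $k^{\tau_0+1}|\alpha-r_0|\le c/2$, then $|\sin k\alpha|\ge\frac c2k^{-\tau_0}$. Otherwise $\eps\ge c'k^{-\tau_0-1}$. In that case $k>N$, and \eqref{eq:good} gives
\[
|\sin k\alpha|\ge\frac{2\eps}{\pi k}\ge c''k^{-\tau_0-2}.
\]
So \eqref{eq:dio} holds with constants independent of $\eps$, $\Gamma$ and $N$.

By Lemma~\ref{lem:reduce}, it remains to invert
\[
T=\Lambda R_\alpha+E,\qquad E=\Lambda\widetilde R_\alpha[e].
\]
Since $\|w\|_d\le C\eps$, Lemmas~\ref{lem:matrix} and~\ref{lem:reduce} give
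\begin{equation}\label{eq:E}
|Eg|_0\le C_*\eps|g|_0,\qquad|Eg|_m\le C_*\eps|g|_m+C_m\|w\|_{m+d}|g|_0 ,
\end{equation}
where $C_*$ is independent of $m$, $\Gamma$ and $N$.

\emph{Step 2: the diagonal.} Let $\Pi$ be the orthogonal projection onto the span of the $Y_k$ with $k\in\mathcal R$ and $k\le N$. For every other even $k$, the entry $t_k=(1+k)^{\lambda+2}\mu_k(\alpha)$ of $\Lambda R_\alpha$ satisfies
\[
|t_k|\ge c_*\Gamma\eps ,
\]
with $c_*>0$ independent of $\Gamma$ and $N$. For $k>N$ this follows from \eqref{eq:good} and Lemma~\ref{lem:zeros}(b). For the finitely many remaining $k$ it holds because $\mu_k(r_0)\ne0$.

Now let $k,k'\in\mathcal R$ be at most $N$, and put $h=h_{\alpha,w}$. By \eqref{eq:A}, Lemma~\ref{lem:reduce} and a change of variables,
\[
\langle(R_\alpha+\widetilde R_\alpha[e])Y_{k'},Y_k\rangle=-c_0^{n+1}\langle D\V(h)g_1,g_2\rangle,
\]
where $g_1=Y_{k'}+O_N(\eps)$ and $g_2=Y_k+O_N(\eps)$ in $C^4(\Sp)$. The operator $L$ is bounded and symmetric, and it kills $Y_k$ and $Y_{k'}$. Hence $\langle Lg_1,g_2\rangle=O_N(\eps^2)$. Since $h=c_0+\eps h_1+O(\eps^2)$, formula \eqref{eq:block} yields
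\[
\Pi T\Pi=\eps\operatorname{diag}(s_k)+O_N(\eps^2),\qquad s_k=-\frac{(1+k)^{\lambda+2}\mu_k'(r_0)\nu_k}{\sin r_0}.
\]
The zeros of $\mu_k$ are simple. Together with Lemma~\ref{lem:zeros}(a), this shows that $|s_k|\ge c_*$ for all $k\in\mathcal R$, after decreasing $c_*$ independently of $N$.

\emph{Step 3: the Neumann series.} Let $T_0$ be the diagonal operator with entries $\eps s_k$ on the range of $\Pi$, and $t_k$ elsewhere. Write $T=T_0(1+S)$ and put $b=\max(1,C_*/c_*)$. Outside the block $\Pi T\Pi$, the operator $T-T_0$ agrees with $E$. Therefore
\begin{align*}
|\Pi Sg|_0&\le O_N(\eps)|\Pi g|_0+b\,|\Pi^\perp g|_0,\\
|\Pi^\perp Sg|_0&\le b\,\Gamma^{-1}\bigl(|\Pi g|_0+|\Pi^\perp g|_0\bigr).
\end{align*}
Fix $\Gamma=16b^2$. For small $\eps$, the operator $S$ has norm at most $1/2$ with respect to the norm $|\Pi g|_0+4b|\Pi^\perp g|_0$. Thus $|S^ig|_0\le C2^{-i}|g|_0$. Since $\Pi$ has finite rank, \eqref{eq:E} also gives
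\[
|Sg|_m\le\tfrac12|g|_m+C_m\eps^{-1}(1+\|w\|_{m+d})|g|_0 .
\]
By induction,
\[
|S^ig|_m\le2^{-i}\bigl(|g|_m+iC_m\eps^{-1}(1+\|w\|_{m+d})|g|_0\bigr).
\]
So the series $T^{-1}=\sum_i(-S)^iT_0^{-1}$ converges in every norm. As $|T_0^{-1}g|_m\le(c_*\eps)^{-1}|g|_m$, the stated estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inverse}]
Take $\eps$ as in Lemma~\ref{lem:invert}. Vary $w$ in the direction $\Theta'\zeta$, with $\zeta\in\mathcal O$. Differentiating $h\circ\Phi=\cos\varrho$ gives
\[
\dot h\circ\Phi=-\sin\varrho\,\Bigl(\dot\varrho-\frac{\varrho'\dot\Phi}{\Phi'}\Bigr)=-\beta\,(\zeta_+-\zeta_-),\qquad\beta=\frac{\Theta_+'\Theta_-'\sin\varrho}{2\Phi'} .
\]
Set $\T f=R_\alpha[A](\beta f)$. Its inverse obeys the estimate of Lemma~\ref{lem:invert}. By \eqref{eq:A},
\begin{equation}\label{eq:DG}
D\G(z)(\Theta'\zeta,\dot v)=\T(\zeta_+-\zeta_-)-\dot v+\zeta\,\partial_\theta\G(z).
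\end{equation}

We claim that $|\overline{\T^{-1}1}|$ is bounded below independently of $\eps$. Let $f=-(\partial_\eps h_\eps\circ\Phi)/\beta$. Then
\[
\T f=(D\V(h_{\alpha,w})\partial_\eps h_\eps)\circ\Theta=\partial_\eps v_\eps+O(\eps^5).
\]
After increasing $d$, this holds in the norm needed to apply Lemma~\ref{lem:invert} with $m=0$. Hence $f=(\partial_\eps v_\eps)\T^{-1}1+O(\eps^3)$ in $C^0$. But $\partial_\eps v_\eps$ is bounded, and $\overline f\to-2\overline{h_1}/\sin r_0=2\alpha_1\ne0$. This proves the claim.

Now define $\dot v\in\R$ and $\zeta\in\mathcal O$ by
\[
\dot v=\overline{\T^{-1}\G(z)}\Big/\,\overline{\T^{-1}1},\qquad\zeta_+-\zeta_-=\T^{-1}(\dot v-\G(z)).
\]
The last equation is solvable because its right side has mean zero. Put $\xi=(\Theta'\zeta,\dot v)$. Lemma~\ref{lem:invert} and \eqref{eq:tame} give
\[
\|\xi\|_0\le C\eps^{-4}\|\G(z)\|_d,\qquad\|\xi\|_m\le C_m\eps^{-4}(1+\|z\|_{m+d}).
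\]
By \eqref{eq:DG}, $\G(z)+D\G(z)\xi=\zeta\,\partial_\theta\G(z)$. This proves \eqref{eq:inverse} for small $\eps$.
\end{proof}

\appendix
\section{A Newton scheme}\label{appA}

This is Moser's iteration \cite{Mos}, with an approximate inverse in the sense of Zehnder \cite{Zeh}. We give the proof because we need the dependence on $M$.

\begin{lem}\label{lem:newton}
Given $d$ and $(C_m)$, there are $M_*$ and $(C_m')$ with the following property. Let $M\ge M_*$, and let $z_0\in\mathcal O\times\R$ satisfy $\|z_0\|_m\le C_m$ for all $m$. Suppose that, at every $z$ with $\|z-z_0\|_d\le1/M$, the map $\G$ satisfies \eqref{eq:tame}, and \eqref{eq:inverse} holds for some $\xi$. If $\|\G(z_0)\|_0\le M^{-20}$, then $\G$ has a zero $z\in\mathcal O\times\R$ with $\|z-z_0\|_m\le C_m'/M$ for all $m$.
\end{lem}

\begin{proof}
Let $S_T$ be smoothing operators, given on $\mathcal O$ by convolution with even kernels and on $\R$ by the identity, such that
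\[
\|S_T\xi\|_{m+l}\le C_{m,l}T^l\|\xi\|_m,\qquad\|\xi-S_T\xi\|_m\le C_{m,l}T^{-l}\|\xi\|_{m+l}.
\]
Put $T_i=M^{(3/2)^i}$ and $z_{i+1}=z_i+S_{T_i}\xi_i$, where $\xi_i$ is given by \eqref{eq:inverse} at $z_i$. We prove by induction that $z_i$ stays in the ball and that $\|\G(z_i)\|_0\le T_i^{-20}$. Constants below are independent of $i$ and of $M\ge2$.

For $m\ge d$ and $l<i$ we have $1+\|z_{l+1}\|_m\le C_mT_l^{d+1}(1+\|z_l\|_m)$. Also $\prod_{l<i}T_l\le T_i^2$, and $\prod_{l<i}(C_m/T_l)$ is bounded for each $m$. Hence $\|z_i\|_m\le C_mT_i^{2d+4}$, and so
\begin{equation}\label{eq:high}
\|\G(z_i)\|_m+\|\xi_i\|_m\le C_mT_i^{2d+5}\qquad\text{for all }m.
\end{equation}
Fix $m$ large in terms of $d$, and then take $M_*$ large. Interpolation with \eqref{eq:high}, together with \eqref{eq:inverse} and the smoothing bounds, gives in turn
\begin{gather*}
\|\G(z_i)\|_d\le T_i^{-19},\qquad\|\xi_i\|_0\le T_i^{-18},\\
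\|\xi_i\|_d\le T_i^{-17},\qquad\|\xi_i-S_{T_i}\xi_i\|_d\le T_i^{-34}.
\end{gather*}
Thus $\|z_{i+1}-z_0\|_d\le C\sum_lT_l^{-17}\le1/M$. By Taylor's formula,
\begin{align*}
\|\G(z_{i+1})\|_0&\le M\|\G(z_i)\|_d^2+C\|\xi_i-S_{T_i}\xi_i\|_d+C\|\xi_i\|_d^2\\
&\le CT_i^{-34}\le T_{i+1}^{-20}.
\end{align*}
This completes the induction. Interpolating once more gives $\|\xi_i\|_m\le C_m/T_i$ for every $m$. So $z_i$ converges in every norm to the required zero.
\end{proof}

\section{Avoiding the Gegenbauer zeros}\label{appB}

Fix compact intervals $J\subset\operatorname{int}J'$, with $J'\subset(0,\pi/2)$, and let $Z_k$ be the set of zeros of $\mu_k$ in $J'$. Estimates of type (b) below appear in \cite[Lemma 14]{BGG} and \cite[Appendix B]{JM}.

\begin{lem}\label{lem:zeros}
There are $c,C>0$ such that, for all large $k$:
\begin{itemize}
\item[(a)] $|\mu_k'(z)|\ge ck^{-\lambda}$ for $z\in Z_k$;
\item[(b)] $|\mu_k(r)|\ge ck^{-\lambda-1}\min\{1,k\dist(r,Z_k)\}$ for $r\in J$;
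\item[(c)] there is an injection $P:Z_k\to\mathbb Z$ such that
\[
\Bigl|z-\frac{\pi P(z)}{4k+2n-4}\Bigr|\le Ck^{-2}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Put $\vartheta=(k+\lambda)r-\lambda\pi/2$. By \eqref{eq:mu} and \eqref{eq:darboux}, there are positive continuous functions $f_1,f_2$ on $J'$ such that
\[
k^{\lambda+1}\mu_k=f_1\sin\vartheta+O(1/k),\qquad k^\lambda\mu_k'=f_2\cos\vartheta+O(1/k).
\]
So, for small $c$, we have $|\mu_k'|\ge ck^{-\lambda}$ wherever $|\mu_k|\le ck^{-\lambda-1}$. This gives (a). Starting from such a point $r\in J$ and moving so that $|\mu_k|$ decreases, we reach a zero within distance $k^\lambda|\mu_k(r)|/c$. This gives (b).

At a zero, $\vartheta=j\pi+O(1/k)$ for an integer $j$. Distinct zeros have distinct $j$, because $\mu_k'$ does not vanish in that range. Take $P=4j+n-2$ to get (c).
\end{proof}

The intervals excluded in the next statement have infinite total length, so a measure estimate does not suffice. We use a potential function argument in the style of Schmidt's game \cite{Sch,FSU}. For the use of badly approximable frequencies in bifurcation problems, see \cite{Bam}.

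\begin{prop}\label{prop:avoid}
For every $\Gamma\ge1$ there is $N$ such that every sufficiently short closed interval $I\subset J$ contains a point $\alpha$ with
\[
\dist\bigl(\alpha,Z_k\cup\tfrac\pi k\mathbb Z\bigr)\ge\Gamma|I|/k^2\qquad\text{for all }k>N.
\]
\end{prop}

\begin{proof}
Take $N$ so large that Lemma~\ref{lem:zeros} applies for $k>N$, and assume $\Gamma|I|\le1$. For $k>N$, call \emph{forbidden} each open interval $F$ of radius $\Gamma|I|/k^2$ centered at a point of $Z_k\cup\frac\pi k\mathbb Z$. Using Lemma~\ref{lem:zeros}(c), label $F$ by a pair of integers $(P,Q)$, where $Q=4k+2n-4$ or $Q=k$. Each label is used at most twice, and for a constant $G$ depending only on $n$ and $J'$,
\[
F\subset\{r:|r-\pi P/Q|\le G/Q^2\},\qquad|F|\le G\Gamma|I|/Q^2 .
\]
Let $q(F)$ be the denominator of $P/Q$ in lowest terms.

Put $\ell_i=256^{-i}|I|$. We construct nested closed intervals $I=I_0\supset I_1\supset\cdots$ of lengths $\ell_i$ such that
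\[
\Psi_i:=\sum_{F\cap I_i\ne\emptyset,\ q(F)^2\le1/\ell_i}\Bigl(\frac{|F|}{\ell_i}\Bigr)^{3/4}\le\frac1{64}.
\]
Their common point lies in no forbidden interval, since otherwise $\Psi_i\to\infty$.

Consider $\Psi_0$. For a given $Q$, the fractions $P/Q$ that occur are at least $\max(\ell_0,1/Q)$ apart, and they lie in an interval of length $\ell_0+2G/Q^2$. There are at most $2+2G$ of them. Hence
\[
\Psi_0\le C\Gamma^{3/4}\sum_{Q>N}Q^{-3/2}\le\frac1{64}
\]
if $N$ is large in terms of $\Gamma$.

Suppose that $\Psi_i\le1/64$, and cut $I_i$ into $256$ equal closed pieces. Every $F$ counted in $\Psi_i$ has $|F|\le\ell_{i+1}$, so it meets at most two pieces. By averaging, we can choose a piece $I_{i+1}$ for which these intervals contribute at most $2\cdot64\,\Psi_i/256\le1/128$ to $\Psi_{i+1}$.

The remaining terms of $\Psi_{i+1}$ have $1/\ell_i<q(F)^2\le1/\ell_{i+1}$. Their reduced fractions are at least $\ell_{i+1}$ apart, and the points $\pi P/Q$ lie within $G\ell_i$ of $I_i$. So the number of these fractions is bounded in terms of $G$. Summing over the multiples $Q=lq$, each fraction contributes at most
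\[
2\sum_{l\ge1}\bigl(256\,G\Gamma|I|/l^2\bigr)^{3/4}.
\]
The total is at most $1/128$ when $|I|$ is small. Thus $\Psi_{i+1}\le1/64$.
\end{proof}

\end{document}
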